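# Monte Carlo meets Interior Point Methods: Posterior Sampling in Nearly Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the cost of one draw from a log-concave density of the form $f(x)\propto\exp(-\sum_{i=1}^n\ell_i(\langle a_i,x\rangle))$ on $\mathbb R^d$. This family contains the posterior of Bayesian logistic regression and the uniform law on a polytope. We show that
$$\widetilde O\big(\min\{n^{2.372},\ nd+\sqrt n\,d^{2.372}\}\big)$$
arithmetic operations suffice. No warm start or smoothness is needed, and the accuracy and the conditioning enter only through logarithms. For $n\ge d^{2.75}$ the cost is that of reading the data, which is optimal up to logarithms. For $n=O(d)$ it is the running time of linear programming, a factor $d$ below the best previous polytope sampler. The sample is read off the solution of a randomly perturbed convex program. That program is solved by tempering, with adaptive importance sampling over the data points.

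## 1 Introduction

Bayesian computation asks for integrals $\int gf$ against a density known up to a constant. Korba and Portier [1] observed that raising importance weights to a power amounts to a step of entropic mirror descent, and so recast this task as an optimization problem. They proved asymptotic convergence and left non-asymptotic guarantees open. Their viewpoint raises a broader question: *is drawing from a posterior more expensive than optimizing it?*

For log-concave regression models the known costs are far apart. A linear program with $n$ constraints in dimension $d$ can be solved in time $\widetilde O(\min\{n^{2.372},nd+d^{2.5}\})$ [2, 3, 4]. Sampling its feasible set takes time $\widetilde O(n^2d^{1.372})$ [5], or $\widetilde O(d^3)$ passes over the constraints [6].

We close this gap, up to logarithmic factors, when $n=O(d)$ and when $n\ge d^{2.75}$, and we narrow it in between (Theorem 5). The method has two parts.

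1. A finite-dimensional form of the dimensional reduction of Parisi and Sourlas [7] turns the draw into a convex program. The program has one term per data point, and each term depends on only polylogarithmically many linear forms.
2. An interior point method solves this program from rough Monte Carlo estimates of low-dimensional means and covariances. On tall data, an iteration visits only about $\sqrt n$ data points, chosen by adaptive importance sampling.

Section 2 presents the convex program. Section 3 gives the algorithm and the main results. Section 4 discusses earlier work and Section 5 treats examples. All proofs are in the Appendix.

We count operations on real numbers. Arithmetic, comparisons, elementary functions and scalar uniform or Gaussian draws have unit cost. The letters $c,C$ denote positive absolute constants that may change from line to line.

## 2 Motivation

The mirror descent iteration of [1] is
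$$q_{k+1}\propto f^{\eta}q_k^{1-\eta}. \tag{1}$$
Suppose that $f$ and $q_k$ are Gaussian, with covariances that differ by a factor $2$. For small $\eta$, the regularized weight $(f/q_k)^\eta$ has relative second moment $\exp(\Theta(\eta^2d))$. Stable weights therefore require about $\sqrt d$ steps, and each step requires new samples and a pass over the data. To reach the cost of optimization, we apply tempering to a different problem.

Let $m\ge4$ be an integer, $\Lambda=m^2$ and $\mathbb T=\mathbb R^2/\Lambda\mathbb Z^2$. Let $K$ and $N$ be the Fourier multipliers on $\mathbb T$ with symbols
$$K(p)=(1+p\cdot p)^m,\qquad N(p)=4\pi m\,(1+p\cdot p)^{m-1},\qquad p\in\tfrac{2\pi}{\Lambda}\mathbb Z^2 .$$
Let $\mathcal V$ be the space of trigonometric polynomials $\varphi:\mathbb T\to\mathbb R^d$ with frequencies $\|p\|\le1$. Its dimension is $rd$, with $r\le m^4$. Draw a standard Gaussian vector $\xi$ in $\mathcal V$, for the inner product of $L^2(\mathbb T)$, and set
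$$J(\varphi)=\tfrac12\langle\varphi,K\varphi\rangle-\langle N^{1/2}\xi,\varphi\rangle+\int_{\mathbb T}U(\varphi(z))\,dz. \tag{2}$$

**Proposition 1.** Let $f\propto\exp(-\|x\|^2/2-U(x))$, where $U\in C^2(\mathbb R^d)$, $0\preceq\nabla^2U\preceq\kappa I$ and $\kappa\ge1$. Let $\varepsilon\in(0,1/2)$, $m\ge C\log(d\kappa/\varepsilon)$ and $\sigma=c\varepsilon/(\kappa\sqrt d)$. Let $\varphi^\star$ minimize $J$ over $\mathcal V$, and let $\xi'\sim\mathcal N(0,I_d)$ be independent of $\xi$. Then the law of $\varphi^\star(0)+\sigma\xi'$ is within $\varepsilon$ of $f$ in total variation.

The proof is in Appendix B.

**Remark 1.** Let $e(z)\in\mathbb R^r$ list the sines and cosines with $\|p\|\le1$, scaled to be orthonormal for $\langle\cdot,K\cdot\rangle$. Write $\varphi(z)=we(z)$, where $w\in\mathbb R^{d\times r}$ has rows $w_j$. If $U(x)=\sum_i\ell_i(\langle a_i,x\rangle)$, then
$$J(w)=\sum_{j=1}^d\Big(\tfrac12\|w_j\|^2-\langle b_j,w_j\rangle\Big)+\sum_i\int_{\mathbb T}\ell_i\big(\langle w^\top a_i,e(z)\rangle\big)\,dz. \tag{3}$$
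The entries of the $b_j$ are independent centered Gaussians with variances at most $4\pi m$. So (3) is a regression problem with the original design and $r$ outputs.

## 3 Sampling by Tempered Moment Matching

### 3.1 Proposed scheme

We solve a more general problem:
$$\text{minimize }\ \sum_{i=1}^nF_i(A_iw)\quad\text{over } w\in\mathbb R^D\text{ such that }A_iw\in\mathbb B\text{ for all }i. \tag{4}$$
Here $\mathbb B$ is the unit ball of $\mathbb R^r$, and the matrices $A_i\in\mathbb R^{r\times D}$ stack into a matrix $\mathbf A$ of rank $D$. The $F_i$ are convex and continuous with $|F_i|\le B$ on $\mathbb B$, where $B\ge Cnr$.

Each index $i$, called a *block*, carries a tilt $s_i\in\mathbb R^r$ and the tempered density proportional to
$$\exp\big(-\beta(F_i(u)+\langle s_i,u\rangle)\big),\qquad u\in\mathbb B. \tag{5}$$
Let $\mu_i$ and $C_i$ be its mean and covariance, and let $\rho_i=A_iw-\mu_i$. We increase $\beta$ while keeping every $\rho_i$, and the vector $\sum_iA_i^\top s_i$, close to zero.

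The algorithm knows only a *snapshot* $(\bar\rho_i,\bar C_i)$ of $(\rho_i,C_i)$. This is a Monte Carlo estimate, possibly made many iterations earlier. Write $|u|_i^2=u^\top\bar C_i^{-1}u$. Fix a small constant $\gamma_0$, then a large constant $C_0$, and put
$$M=C_0\log B,\qquad \zeta=\gamma_0/M,\qquad \alpha=\zeta/M,\qquad h=\gamma_0\alpha/\sqrt{nr}.$$

> **Algorithm 1** *(Tempered moment matching)*
>
> Set $w=0$, $s=0$, $\beta=B^{-3}$, and take a snapshot of every block. While $\beta<4nrB$:
>
> 1. Let $\bar\psi_i=e^{M|\bar\rho_i|_i}$. Let $v_i$ point in the direction of $\bar\rho_i$ (any fixed direction if $\bar\rho_i=0$), with $|v_i|_i=\alpha\bar\psi_i/\|\bar\psi\|_2$.
> 2. Given an approximation $\widetilde H$ of $H=\sum_iA_i^\top\bar C_i^{-1}A_i$, solve $\widetilde H\delta=\sum_iA_i^\top(\beta s_i-\bar C_i^{-1}v_i)$. Let $x_i=A_i\delta$ and $y_i=-v_i-x_i$.
> 3. Select the blocks independently, with probabilities $\pi_i$. Give block $i$ the importance weight $\omega_i=1/\pi_i$ if it is selected, and $\omega_i=0$ otherwise.
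> 4. Set $w\leftarrow w+\delta$, $\ s_i\leftarrow s_i+\omega_i\bar C_i^{-1}y_i/\beta$, and then $\beta\leftarrow(1+h)\beta$. Renew some of the snapshots.

We use two policies, both detailed in Appendix C.

* The *exhaustive policy* takes $\pi_i=1$ and $\widetilde H=H$. It renews a snapshot only after the block has moved appreciably.
* The *adaptive policy* renews the selected blocks and takes
$$\pi_i=\min\Big\{1,\ M\Big(\frac{\sqrt n\,(|x_i|_i^2+|v_i|_i^2)}{\alpha^2}+\tau_i+\frac1{\sqrt n}\Big)\Big\}, \tag{6}$$
where $\tau_i$ estimates the leverage of block $i$. The last term plays the role of the safe density in [1]: it guarantees that no block is forgotten. This policy never forms the full vectors $v,x,y$.

**Proposition 2.** Suppose that each $F_i$ can be evaluated to any accuracy $\epsilon\in(0,1)$ in $(r\log(B/\epsilon))^{O(1)}$ operations. With probability at least $1-1/B$, Algorithm 1 returns a feasible point of (4) whose value is within $1/B$ of the minimum. Up to a factor $(r\log B)^{O(1)}$, its cost is $n^{2.372}$ under the exhaustive policy and $nD+\sqrt n\,D^{2.372}$ under the adaptive policy.

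### 3.2 Running time of the sampler

Let $f=e^{-V}/Z$ be a probability density, where $V(x)=\sum_{i=1}^n\ell_i(\langle a_i,x\rangle)$, $n\ge d$ and $\|a_i\|\le1$. We are given a number $L\ge1+\log n$ for which the following hold.

**(A1)** Each $\ell_i$ is convex and continuous on a closed interval $I_i$, and equals $+\infty$ elsewhere. On $I_i$ it is given as a piecewise polynomial with at most $L$ pieces, each of degree at most $L$. Its coefficients and finite breakpoints are at most $e^L$ in absolute value.

**(A2)** Each $I_i$ contains $[-e^{-L},e^{-L}]$, and $\int\|x\|f\le e^L$.

Assumption (A1) allows kinks and hard constraints. It covers analytic losses such as the logistic one by approximation (Section 5). Assumption (A2) asks only for a strictly feasible point and a crude scale. The origin may lie exponentially far from the bulk of $f$, and $f$ may be exponentially ill conditioned.

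From now on, $\widetilde O$ hides a fixed power of $L+\log(1/\varepsilon)$. We call a quantity *moderate* if it is at most $\exp(\widetilde O(1))$. The next two lemmas connect these assumptions to Propositions 1 and 2.

**Lemma 3.** Assume (A1) and (A2). In $\widetilde O(nd)$ operations one can construct
$$\widetilde V(x)=\frac{\|x\|^2}{2R_0^2}+\sum_{i=1}^{n+d}\widetilde\ell_i(\langle a_i,x\rangle)\qquad\text{with}\qquad\int|e^{-\widetilde V}-e^{-V}|\le C\varepsilon Z .$$
Here $a_{n+1},\dots,a_{n+d}$ is the standard basis. The $\widetilde\ell_i$ are convex $C^2$ piecewise polynomials on $\mathbb R$, with $\widetilde O(1)$ pieces of degree $\widetilde O(1)$. The radius $R_0\ge1$, the coefficients, the breakpoints, $\sup|\widetilde\ell_i'|$ and $\sup\widetilde\ell_i''$ are all moderate.

**Lemma 4.** Let $\ell$ be a function with the properties of the $\widetilde\ell_i$, and let $m=\widetilde O(1)$. If $\|u\|$ is moderate, then $\int_{\mathbb T}\ell(\langle u,e(z)\rangle)\,dz$ can be computed to accuracy $\epsilon\in(0,1)$ in $\widetilde O(1)\cdot\log^{O(1)}(2/\epsilon)$ operations.

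> **Algorithm 2** *(Sampler)*
>
> 1. Replace $V$ by $\widetilde V$, and rescale $x$ so that $R_0=1$.
> 2. Draw $\xi$ and minimize (3) with Algorithm 1, using the cheaper policy.
> 3. Return $we(0)+\sigma\xi'$ in the original scale.

**Theorem 5.** Assume (A1) and (A2), and let $\varepsilon\in(0,1/2)$. Algorithm 2, run at accuracy $c\varepsilon$, returns a point whose law is within $\varepsilon$ of $f$ in total variation. It uses
$$\widetilde O\big(\mathsf T(n,d)\big)\ \text{ operations, where }\ \mathsf T(n,d)=\min\{n^{2.372},\ nd+\sqrt n\,d^{2.372}\}.$$

**Remark 2 (optimality).** For $n\ge d^{2.75}$ the bound is $\widetilde O(nd)$. When $n\ge2d$ and the design is given as a dense array, any sampler with a small constant error must read $\Omega(nd)$ entries. To see this, take the cube $[-1,1]^d$ and add $n-d$ constraints $\langle a_i,x\rangle\le1/2$ with $a_i=0$. Changing any one of these zero entries to $1$ moves the target by $1/4$ in total variation.

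For $n=O(d)$, a faster sampler would give an equally fast algorithm for linear programming. Indeed, a draw from $e^{-\beta\langle b,x\rangle}$ on a polytope minimizes $\langle b,x\rangle$ up to $d/\beta$ in expectation.

### 3.3 Regularized weights and the normalizing constant

Potentials of our form are closed under convex combinations. Theorem 5 therefore lets us draw from the ideal iterates (1) themselves, with no kernel approximation. The product of the regularized weights along these iterates is an annealed importance sampling estimate [8] of $Z$.

**Corollary 6.** Under (A1) and (A2), one can compute $\widehat Z$ such that $|\widehat Z/Z-1|\le\varepsilon$ with probability at least $3/4$, in $\widetilde O(d\,\mathsf T(n,d)/\varepsilon^2)$ operations.

## 4 Related work

**Regularized importance sampling.** The scheme of [1] was extended to a fixed exponent in [9] and related to tempering in [10]. These methods apply well beyond log-concave targets, but come with no polynomial bound on their cost. We restrict the target and obtain such a bound, with a different algorithm.

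**Markov chain samplers.** Interior point geometry has been used to design random walks since Kannan and Narayanan [11]. The fastest such method is that of Gu, Shi, Tian and Yang [5], which takes $\widetilde O(n)$ iterations of cost $O(nd^{1.372})$. For general log-concave targets, Liu, Peng, Stepin and Tang [6] round the target with $\widetilde O(d^3)$ evaluations, after which [12] applies. In our setting each evaluation involves all $n$ terms. Theorem 5 improves on these bounds by a polynomial factor for all $n\ge d$. The $d^{o(1)}$ gradient queries of [13] require a constant condition number and unrestricted computation.

**Dimensional reduction.** The identity behind Proposition 1 is due to Parisi and Sourlas [7], for the operator $1-\Delta$ on the whole plane. Rigorous versions are in [14, 15]. We prove the quantitative, finite-dimensional form that the algorithm needs, using a decay argument in the style of Combes and Thomas [16]. Sampling by solving a perturbed optimization problem is also the idea of perturb-and-MAP [17] and randomize-then-optimize [18].

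**Fast interior point methods.** Algorithm 1 borrows several devices from this literature:

* the exponential potential and lazy updates from [2], extended to blocks in [19];
* the dyadic schedule and the sketching tree from [20, 21];
* randomly sparsified steps with corrected infeasibility from [22].

These works use exact derivatives of a barrier, which we do not have for the terms of (3). We work instead with rough moments of (5), which amounts to the dual form of the entropic barrier [23].

## 5 Examples

**Polytopes and nonsmooth regression.** Take $\ell_i=0$ on $I_i$. Theorem 5 then samples any polytope that lies between the centered balls of radii $e^{-L}$ and $e^L$. Quadratic, absolute, quantile, hinge and Huber losses satisfy (A1) directly. This covers truncated Gaussians and the Bayesian lasso.

**Bayesian logistic regression.** Consider the model used in [1], with the prior precision held fixed. Assume that the norms of the covariates, the prior precision and its inverse are moderate.

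The loss is $\ell(u)=\log(1+e^{-u})$. Its second derivative is at most $e^{-|u|}$ on $\mathbb R$, and is bounded and analytic on $|\operatorname{Im}u|\le2$. Cover $|u|\le\log(4/\epsilon)$ by unit intervals. On each one, replace $\ell''$ by a Taylor polynomial of degree $O(\log(1/\epsilon))$, raised by its error bound so that it is nonnegative. Elsewhere replace $\ell''$ by $0$. Integrating twice gives a convex piecewise polynomial within $\epsilon|u|$ of $\ell$.

The posterior is sub-Gaussian with moderate parameters. For a moderate $1/\epsilon$, the replacement therefore changes it by at most $\varepsilon$ in total variation. So a posterior draw costs $\widetilde O(nd)$ once $n\ge d^{2.75}$, even for separable, collinear or misspecified data.

## 6 Conclusion

For log-concave regression models that are nearly square or sufficiently tall, sampling matches the cost of linear programming up to logarithmic factors. In the tall case this cost is optimal.

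The result has limits. It concerns arithmetic complexity, and the powers of the logarithms are large, so we make no practical claim. Multimodal targets are not covered. For intermediate $n$, it remains open to replace $\sqrt n\,d^{2.372}$ by the $d^{2.5}$ known for linear programming.

## A Proofs of the lemmas

### A.1 Proof of Lemma 3

*Truncation.* Add the $d$ constraints $|x_j|\le e^L/\varepsilon$ as new terms of $V$. By Markov's inequality this removes mass at most $\varepsilon Z$. The support $\mathcal K$ now lies in the ball of radius $R=\sqrt d\,e^L/\varepsilon$, so we may intersect every $I_i$ with $[-R,R]$. On these intervals the $\ell_i$ have a common moderate Lipschitz constant $G$. Put $\Gamma=2nGR$.

*Extension.* Extend each $\ell_i$ linearly on both sides of $I_i$, with outward slope $S\ge G$. The extension is convex. Let $x_0\in\partial\mathcal K$. Some $\langle a_i,x_0\rangle$ is an endpoint of $I_i$, and so has modulus at least $e^{-L}$. For $u\ge0$ and $0\le t\le1$, the extended potential therefore satisfies
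$$V((1+u)x_0)\ge V(x_0)+(Se^{-L}-\Gamma)u,\qquad V(tx_0)\le V(x_0)+\Gamma(1-t).$$
Integrate in polar coordinates, using $1+u\le e^u$ and $e^{-(1-t)}\ge t$. The ratio of the mass outside $\mathcal K$ to the mass inside is at most $(d+\Gamma)/(Se^{-L}-\Gamma-d)$. A moderate $S$ makes this at most $\varepsilon$.

*Smoothing.* Convolve each $\ell_i$ twice with the uniform density on $[-\epsilon,\epsilon]$, where $\epsilon=\varepsilon/(4nS)$. This changes $V$ by at most $\varepsilon$. The result is a convex $C^2$ piecewise polynomial, with slope at most $S$ and second derivative at most $S/\epsilon$.

Finally take $R_0=R/\sqrt\varepsilon$. The Gaussian factor is at most $1$ everywhere and at least $e^{-\varepsilon}$ on $\mathcal K$. ∎

### A.2 Proof of Lemma 4

In this proof we include $\log(2/\epsilon)$ among the quantities hidden by $\widetilde O$. Let $\vartheta>0$ be sufficiently small, with $1/\vartheta$ moderate.

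*A subdivision.* Let $Q\ne0$ be a univariate polynomial of degree $k$. Call an interval of length $l$ *good* if the Taylor coefficients of $Q$ at its midpoint satisfy $|Q_0|>\sum_{j\ge1}|Q_j|l^j$. In that case $Q$ has no zero in the complex disc of radius $l$ around the midpoint.

Conversely, an interval is good if no zero lies within $2kl$ of its midpoint, because $(1+\frac1{2k})^k<2$. Bisect the intervals that are not good, starting from $[0,1]$. At each depth there are $O(k^2)$ of them. So, for any $\vartheta'>0$, we can cover all of $[0,1]$ except a length $\vartheta'$ with $O(k^2\log(2k/\vartheta'))$ good intervals.

*Reduction to a polynomial.* Rescale $\mathbb T$ to $[0,1]^2$, with coordinates $(x,y)$. Replace $\langle u,e(z)\rangle$ by a Taylor polynomial of degree $k=\widetilde O(1)$ and error at most $\vartheta$. Add $\vartheta y^{k+1}$ and a constant drawn uniformly from $[0,\vartheta]$, and call the result $P$. Since $\ell$ has a moderate Lipschitz constant, it is enough to integrate
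$$G(x)=\int_0^1\ell(P(x,y))\,dy .$$

*The inner integral.* Let $b$ range over the breakpoints of $\ell$. For fixed $x$, apply the subdivision to $\prod_b(P(x,\cdot)-b)$. On each good interval the integrand is a single polynomial, which we integrate exactly. This evaluates $G(x)$ to any moderate precision in $\widetilde O(1)$ operations.

*The outer integral.* Apply the subdivision to
$$Q(x)=\prod_b\big(P(x,0)-b\big)\big(P(x,1)-b\big)\operatorname{disc}_y(P-b).$$
This polynomial has degree $\widetilde O(1)$, and the random constant makes it almost surely nonzero.

Consider the disc attached to a good interval. On it, the roots $y(x)$ of $P(x,\cdot)=b$ are simple, hence holomorphic. They are of moderate size, since the leading coefficient is $\vartheta$. Along the real diameter of the disc, real roots stay real, and they cross neither each other nor $0$ and $1$.

So on that diameter $G$ is a fixed sum of $\widetilde O(1)$ polynomials in $x$ and these roots. It thus extends holomorphically to the disc, with a moderate bound. Interpolation at $\widetilde O(1)$ Chebyshev nodes then integrates $G$ over the interval to the required precision. The uncovered part of $[0,1]$ contributes negligibly, because $G$ is moderate. ∎

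## B Proof of Proposition 1

In this section, $a\approx b$ means $|a-b|\le(d\kappa m)^C2^{-m/2}$. Let $\|u\|_K^2=\langle u,Ku\rangle$. Uniformly in $\theta\in\mathbb R^2$,
$$\Lambda^{-2}\sum_p(1+\|p+\theta\|^2)^{-2}\le C. \tag{7}$$
In particular $\sup_z\|u(z)\|\le C\|u\|_K$.

### B.1 Kernel estimates

Let $H(z)$ and $H'(z)$ be measurable fields of symmetric matrices between $0$ and $\kappa I$. Put $R=(K+H)^{-1}$ and $R'=(K+H')^{-1}$. For an operator $T$, define its kernel by $T(z,0)b=(T\delta_0b)(z)$ for $b\in\mathbb R^d$.

**Lemma 7.** For $z\in[-\Lambda/2,\Lambda/2]^2$ and $j=1,2$,
$$\|R(z,0)\|+\|(RNR')(z,0)\|\le Cm\,e^{-\|z\|/m},\qquad (RN\partial_jR)(z,0)\approx-2\pi z_jR(z,0).$$

*Proof.* Let $\theta=\theta_0+ia\in\mathbb C^2$ with $\|a\|\le1/m$, and put $P=p+\theta_0$. Then $K(p+\theta)$ is the $m$-th power of
$$1+\|P\|^2-\|a\|^2+2iP\cdot a .$$
The argument of this number is at most $\|a\|/\sqrt{1-\|a\|^2}<\pi/(3m)$ in absolute value. Its modulus is within a factor $1\pm m^{-2}$ of $1+\|P\|^2$. Hence
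$$\operatorname{Re}K(p+\theta)\ge\tfrac38K(P),\qquad|K(p+\theta)|\le2K(P),\qquad|N(p+\theta)|\le CmK(P).$$

Let $K_\theta$ and $N_\theta$ be the multipliers with these shifted symbols. Since $H\succeq0$, the Lax–Milgram theorem shows that $R_\theta=(K_\theta+H)^{-1}$ exists, and it is holomorphic in $\theta$. By (7), the kernel of $R_\theta$ is bounded by $C$ and that of $R_\theta N_\theta R'_\theta$ by $Cm$.

Shifting $\theta$ by a lattice frequency $p$ conjugates all these operators by $e^{ip\cdot z}$. So $\theta\mapsto e^{i\theta\cdot z}R_\theta(z,0)$ is periodic, and has a Fourier series
$$e^{i\theta\cdot z}R_\theta(z,0)=\sum_{y\in\Lambda\mathbb Z^2}c_y\,e^{-i\theta\cdot y}.$$
In the integral that defines $c_y$, move the contour to $a=(z+y)/(m\|z+y\|)$. This gives $\|c_y\|\le Ce^{-\|z+y\|/m}$. Summing at $\theta=0$ bounds $R(z,0)$. The same argument bounds $(RNR')(z,0)$.

Now differentiate the series in $\theta_j$ at $0$. The right side gives at most $\sum_{y\ne0}\|y\|\|c_y\|\le C\Lambda e^{-m/2}$. Since $\partial K/\partial p_j=p_jN/(2\pi)$, the left side gives
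$$i\Big(z_jR(z,0)+\frac1{2\pi}(RN\partial_jR)(z,0)\Big). \qquad∎$$

Let $\Pi$ be the orthogonal projection onto $\mathcal V$, and let $R_{\mathcal V}=(K+\Pi H\Pi)^{-1}\Pi$. We check that $R_{\mathcal V}$ is close to $R$.

Let $u=R\delta_zb$ with $\|b\|=1$. The measure $Ku=\delta_zb-Hu$ has total mass at most $C\kappa\Lambda^2$, which bounds its Fourier coefficients. With (7), this gives
$$\|(1-\Pi)u\|_K^2\le C\kappa^2\Lambda^2\sum_{\|p\|>1}K(p)^{-1}\le C\kappa^2\Lambda^42^{-m}.$$
Moreover, $R_{\mathcal V}\delta_zb$ is the projection of $u$ onto $\mathcal V$ for the quadratic form $K+H$, and $K\preceq K+H\preceq(1+\kappa)K$. Hence $\|(R-R_{\mathcal V})\delta_zb\|_K\approx0$.

Finally $(1+\|p\|)N(p)\le CmK(p)$. So replacing $R,R'$ by $R_{\mathcal V},R'_{\mathcal V}$ changes each kernel in Lemma 7 by $\approx0$.

### B.2 A Stein identity

Write $\varphi=\varphi^\star$, $V(x)=\|x\|^2/2+U(x)$ and $H(z)=\nabla^2U(\varphi(z))$. The optimality condition is
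$$K\varphi+\Pi\nabla U(\varphi)=N^{1/2}\xi. \tag{8}$$
So $\xi\mapsto\varphi$ is $C^1$ and Lipschitz, with derivative $R_{\mathcal V}N^{1/2}$. This map commutes with translations of $\mathbb T$. Therefore $\varphi$ is stationary and $\partial_j\varphi=R_{\mathcal V}N^{1/2}\partial_j\xi$.

Let $F\in C^1(\mathbb R^d)$ be $1$-Lipschitz, and let $G=\langle b,\nabla V\rangle$ for a unit vector $b$. Define
$$S(z)=\mathbb E\big[F(\varphi(0))\,G(\varphi(z))\big],\qquad\chi(z)=\mathbb E\big[\nabla G(\varphi(z))^\top R(z,0)\nabla F(\varphi(0))\big].$$
We compute $\int_{\mathbb T}\chi$ in two ways.

*First way.* Viewing $b$ as a constant field, we have $\nabla G(\varphi(\cdot))=(K+H)b$. Hence
$$\int_{\mathbb T}\chi=\mathbb E\langle b,\nabla F(\varphi(0))\rangle .$$

*Second way.* As functions of $\xi$, the variables $\Phi_1=F(\varphi(0))$ and $\Phi_2=G(\varphi(z))$ have gradients $N^{1/2}R_{\mathcal V}\delta_0\nabla F$ and $N^{1/2}R_{\mathcal V}\delta_z\nabla G$. Gaussian integration by parts gives
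$$\partial_jS(z)=\mathbb E\big[\Phi_1\langle\nabla\Phi_2,\partial_j\xi\rangle\big]=\mathbb E\langle\nabla\Phi_2,\partial_j\nabla\Phi_1\rangle .$$
For smooth $\Phi_2$ the second derivatives cancel, because $\partial_j$ is antisymmetric. The Lipschitz case follows by mollification. The right side equals $\mathbb E[\nabla G^\top(R_{\mathcal V}N\partial_jR_{\mathcal V})(z,0)\nabla F]$. Section B.1 therefore gives
$$\nabla S(z)\approx-2\pi z\,\chi(z).$$
It also gives $\chi(z)\approx0$ for $\|z\|\ge\Lambda/2$. The function $1/\|z\|$ is locally integrable in the plane, so
$$\int_{\mathbb T}\chi\approx-\frac1{2\pi}\int_{\|z\|\le\Lambda/2}\frac{z\cdot\nabla S(z)}{\|z\|^2}\,dz=S(0)-\bar S,$$
where $\bar S$ is the average of $S$ on the circle $\|z\|=\Lambda/2$.

It remains to bound $\bar S$. Integrating (8) over $\mathbb T$ and using stationarity gives $\mathbb E\Phi_2=0$. Let $\xi_t$ be a standard Gaussian vector with correlation $t$ with $\xi$. The Gaussian covariance formula gives
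$$S(z)=\int_0^1\mathbb E\langle\nabla\Phi_2(\xi),\nabla\Phi_1(\xi_t)\rangle\,dt .$$
The integrand involves a kernel $(R_{\mathcal V}NR'_{\mathcal V})(z,0)$, which is $\approx0$ on the circle. So $\bar S\approx0$.

Comparing the two computations, we find that $Y=\varphi(0)$ satisfies
$$\mathbb E\langle b,\nabla F(Y)\rangle\approx\mathbb E\big[F(Y)\langle b,\nabla V(Y)\rangle\big]. \tag{9}$$

### B.3 End of the proof

Let $\nu$ be the density of $Y+\sigma\xi'$. Let $\psi$ be a vector field with $\|\psi\|\le1$, and put $\psi_\sigma(x)=\mathbb E\psi(x+\sigma\xi')$. Since $\nabla V$ is $2\kappa$-Lipschitz,
$$\int\langle\psi,\nabla\nu+\nu\nabla V\rangle\le\mathbb E\big[\langle\psi_\sigma,\nabla V\rangle(Y)-\operatorname{div}\psi_\sigma(Y)\big]+2\kappa\sigma\sqrt d .$$
The coordinates of $\psi_\sigma$ are $1/\sigma$-Lipschitz. Apply (9) to each of them and take the supremum over $\psi$:
$$\int\|\nabla(\nu/f)\|\,f\le\sigma^{-1}(d\kappa m)^C2^{-m/2}+2\kappa\sigma\sqrt d .$$
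Since $\nabla^2V\succeq I$, the density $f$ satisfies the $L^1$ Poincaré inequality $\int|g-\int gf|\,f\le C\int\|\nabla g\|f$ [24]. Taking $g=\nu/f$ concludes the proof. ∎

## C Proof of Proposition 2

We first show that three conditions keep Algorithm 1 on track, and then verify them for each policy. In this section, $\widetilde O$ hides powers of $r\log B$. The number of iterations is $T=O(h^{-1}\log B)=\widetilde O(\sqrt n)$.

### C.1 Facts on log-concave densities

Let $X$ have density proportional to $e^{-E}$ on $\mathbb B$, with $E$ convex. Let $\mu$ and $\Sigma$ be its mean and covariance. We use the following known results.

* **(F1)** $\mathbb E\,E(X)\le\min E+r$ and $\operatorname{Var}E(X)\le r$ [25].
* **(F2)** Standardized linear forms of $X$ have uniformly exponential tails. Any halfspace containing a point $u$ has probability at least $1/e-\|\Sigma^{-1/2}(u-\mu)\|$ [26].
* **(F3)** If $E$ oscillates by at most $B'\ge2$, one can sample $X$ within $\epsilon$ in total variation using $(r\log(B'/\epsilon))^{O(1)}$ operations and evaluations of $E$, each to that many digits [26, 27].

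For (F3), a starting point is supplied by the ellipsoid method, and $\{E\le\min E+1\}$ contains a ball of radius $1/B'$ by convexity.

By (F2) and (F3), a snapshot of relative accuracy $c\zeta$ costs $\widetilde O(1)$ operations and fails with probability at most $e^{-M}$, provided that $\|s_i\|\le\exp(\widetilde O(1))$.

Write $\|u\|_i^2=u^\top C_i^{-1}u$ for the exact local norm, and put $\gamma_i=\|\rho_i\|_i$.

**Lemma 8.** Replace $s_i$ by $s_i+C_i^{-1}y/\beta$, where $\|y\|_i\le c$. Then replace $\beta$ by $(1+h')\beta$, where $0\le h'\le h$. The new mean and covariance satisfy
$$\|\mu_i'-\mu_i+y\|_i\le C(\|y\|_i^2+h'\sqrt r),\qquad e^{-a}C_i\preceq C_i'\preceq e^aC_i\quad\text{with } a=C(\|y\|_i+h'\sqrt r).$$

*Proof.* Along a path of densities, the derivative of an expectation is a covariance with the score. Suppose that the score has standard deviation $b$. By Cauchy–Schwarz, the mean moves at speed at most $b$ in the local norm. By (F2), the variance of any linear form changes at relative rate at most $Cb$.

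Along the tilt, $b=\|y\|_i$ at the start, and $b$ stays below $2\|y\|_i$ by Grönwall's lemma. The velocity of the mean is exactly $-\Sigma C_i^{-1}y$, where $\Sigma$ is the current covariance. Along the change of temperature, (F1) gives $b\le\sqrt r$ per unit of $\log\beta$. Integrating along the two paths gives the claim. ∎

### C.2 Staying on the path

Let $\Delta=\beta\sum_iA_i^\top s_i$. The three conditions, imposed at every iteration, are as follows.

* **(S)** For every $i$, $\ e^{-\zeta}C_i\preceq\bar C_i\preceq e^\zeta C_i$ and $|\bar\rho_i-\rho_i|_i\le\zeta$.
* **(N)** $0.99H\preceq\widetilde H\preceq1.01H$ and $\|H^{-1/2}\Delta\|\le\alpha$.
* **(W)** For every $i$, $\ \pi_i\ge\min\{1,|y_i|_i/\zeta\}$.

For stacked vectors, write $|x|^2=\sum_i|x_i|_i^2$. We have $|v|=\alpha$ and $\|H^{-1/2}\sum_iA_i^\top\bar C_i^{-1}v_i\|\le|v|$. So (N) implies $|x|\le3\alpha$ and $|y|\le4\alpha$.

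Call $|x_i|_i+\omega_i|y_i|_i+h\sqrt r$ the *drift* of block $i$ in one iteration. By Lemma 8, (S) holds as long as the total drift of each block since its last snapshot is at most $c\zeta$.

**Lemma 9.** Let $\Psi=\sum_i\psi_i$, where $\psi_i=e^{M\gamma_i}$. Suppose that (S), (N), (W) hold and that $\max_i\gamma_i\le\gamma_0$. Then the next value of $\Psi$ satisfies $\mathbb E\Psi'\le\Psi+Cn\,e^{M\gamma_0/2}$.

*Proof.* Put $t_i=|v_i|_i+|y_i|_i$ and
$$z_i=x_i+\omega_iy_i=-v_i+(\omega_i-1)y_i .$$
By (W),
$$\omega_i|y_i|_i\le\zeta,\qquad|z_i|_i\le2\zeta,\qquad\mathbb Ez_i=-v_i,\qquad\mathbb E|z_i|_i^2\le\zeta t_i .$$
Apply Lemma 8 with $y=\omega_iC_i\bar C_i^{-1}y_i$, and use (S). This gives $\gamma_i'\le\gamma_i+X_i$, where
$$X_i=\|\rho_i+z_i\|_i-\gamma_i+C\big(\gamma_0\omega_i|y_i|_i+h\sqrt r\big).$$
We have $M|X_i|\le C\gamma_0\le1$ and $M\,\mathbb EX_i^2\le C\gamma_0(t_i+h\sqrt r)$.

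Suppose first that $\gamma_i\ge\gamma_0/2$. Then
$$\|\rho_i+z_i\|_i-\gamma_i\le\frac{\rho_i^\top C_i^{-1}z_i}{\gamma_i}+\frac{\|z_i\|_i^2}{\gamma_0}.$$
By (S), $\rho_i^\top C_i^{-1}v_i\ge\gamma_i|v_i|_i/2$. Also $\zeta/\gamma_0=1/M\le\gamma_0$. Using $e^u\le1+u+u^2$ for $|u|\le1$, we get
$$\mathbb E\psi_i'\le\psi_i+M\psi_i\Big(-\tfrac12|v_i|_i+C\gamma_0t_i+Ch\sqrt r\Big).$$
If instead $\gamma_i<\gamma_0/2$, then $\psi_i'\le e\psi_i$. The same inequality then holds after adding $Ce^{M\gamma_0/2}$ to its right side.

Now sum over $i$. By (S), $\bar\psi_i/\psi_i$ lies between $e^{-2\gamma_0}$ and $e^{2\gamma_0}$, so $\sum_i\psi_i|v_i|_i\ge\alpha\|\psi\|_2/2$. By Cauchy–Schwarz,
$$\sum_i\psi_it_i\le5\alpha\|\psi\|_2,\qquad h\sqrt r\sum_i\psi_i\le\gamma_0\alpha\|\psi\|_2 .$$
For small $\gamma_0$, the negative term dominates. ∎

Initially the densities (5) are within a factor $\exp(2B^{-2})$ of the uniform density on $\mathbb B$. Since $w=0$, this gives $\gamma_i\le\gamma_0/2$. Stop the process when a hypothesis of Lemma 9 first fails. By Markov's inequality, the probability that some $\gamma_i$ exceeds $\gamma_0$ at that time is at most $CnTe^{-M\gamma_0/2}$.

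**Lemma 10.** Suppose that $\max_i\gamma_i\le2\gamma_0$, that each $\bar C_i$ is within a factor $2$ of $C_i$, and that $\|H^{-1/2}\Delta\|\le2\alpha$. Then $w$ is feasible for (4), its value is within $4nr/\beta$ of the minimum, and $\|s_i\|\le\exp(\widetilde O(1))$ for every $i$.

*Proof.* Put $s_i'=s_i-\beta^{-1}\bar C_i^{-1}A_iH^{-1}\Delta$. Then $\sum_iA_i^\top s_i'=0$. By Lemma 8, the residuals for the tilts $s_i'$ have local norm at most $1/10$.

Let $E_i=\beta(F_i+\langle s_i',\cdot\rangle)$. By (F1), the convex set $\{u\in\mathbb B:E_i(u)\le\min E_i+4r\}$ has probability at least $3/4$. By (F2), every halfspace containing $A_iw$ has probability at least $1/e-1/10>1/4$. So $A_iw$ cannot be separated from this set, and belongs to it. In other words, for every $u_i\in\mathbb B$,
$$F_i(A_iw)+\langle s_i',A_iw\rangle\le F_i(u_i)+\langle s_i',u_i\rangle+4r/\beta .$$

Sum over $i$, with $u_i=A_iw'$ for a feasible $w'$. The linear terms cancel, which proves the claim on the value.

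Now sum with $u_i=-s_i'/\|s_i'\|$ instead. This gives $\sum_i\|s_i'\|\le n(2B+4r/\beta)=B^{O(1)}$. So $E_i$ oscillates by at most $B^{O(1)}$, and its sublevel set $\{E_i\le\min E_i+1\}$ contains a ball of radius $B^{-O(1)}$. The corresponding density is therefore at most $\exp(\widetilde O(1))$, and its covariance is at least $\exp(-\widetilde O(1))I$. The difference $\beta(s_i-s_i')$ has norm $O(\alpha)$ with respect to this covariance, which bounds $\|s_i\|$. ∎

It remains to maintain (S), (N) and (W) within the stated time. Each estimate below fails with probability at most $B^{O(1)}e^{-cM}$. For large $C_0$, the total failure probability is therefore at most $1/B$.

### C.3 The exhaustive policy

Here $\omega_i=1$ and $\widetilde H=H$. So $\Delta$ remains $0$, and (N) and (W) hold. Moreover $\sum_ix_i^\top\bar C_i^{-1}y_i=0$, which gives $|x|,|y|\le\alpha$.

*Snapshots.* Let $j_1=\lceil\log_4n\rceil$. After iteration $k$, renew all snapshots if $2^{j_1}$ divides $k$. Otherwise, for each $j$ such that $2^j$ divides $k$, renew the blocks for which the sum of $|x_i|_i+|y_i|_i$ over the last $2^j$ iterations exceeds $2\alpha$. The vector of these sums has Euclidean norm at most $2^{j+1}\alpha$, so at most $4^j$ blocks qualify.

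The period since a block was last renewed is a disjoint union of at most $2j_1$ dyadic windows, and none of them triggered a renewal. Its drift is thus at most $4j_1\alpha+2^{j_1}h\sqrt r\le c\zeta$. This proves (S).

Say that iteration $k$ has *level* $j$ if $j\le j_1$ is maximal such that $2^j$ divides $k$. During the $2^j$ iterations that end at such a $k$, the number of renewals is $O(\sum_{l\le j}2^{j-l}4^l)=O(4^j)$. In particular there are $\widetilde O(n)$ renewals in total.

*Linear algebra.* Let $Q=\mathbf AH^{-1}\mathbf A^\top$. Then $x=-(\alpha/\|\bar\psi\|_2)\,Qg$, for a vector $g$ whose $i$-th block changes only when snapshot $i$ is renewed.

Suppose that the matrices $\bar C_i^{-1}$ change on a set $\mathcal S$ of blocks, by a block diagonal matrix $P$. By the Woodbury identity, $Q$ becomes
$$Q-Q_{\cdot\mathcal S}\,(I+PQ_{\mathcal S\mathcal S})^{-1}P\,Q_{\mathcal S\cdot}. \tag{10}$$
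We update $Q$ and $Qg$ explicitly only at iterations whose level satisfies $4^j\ge n^{0.3}$. Between two such iterations, $|\mathcal S|=O(n^{0.3})$. Formula (10) then yields $x$ from the stored $Q$ and $Qg$ in $\widetilde O(n^{1.3})$ operations per iteration.

Let $\mathsf w(a)$ be the exponent for multiplying an $n\times n^a$ matrix by an $n^a\times n$ matrix. It is convex in $a$, with $\mathsf w(0.3)=2$ [28] and $\mathsf w(1)<2.3714$ [4]. A level with $4^j=n^a$ occurs $\widetilde O(n^{(1-a)/2})$ times. Its updates therefore have total exponent $(1-a)/2+\mathsf w(a)$. By convexity, this is at most $\max\{2.35,\mathsf w(1)\}<2.372$ on $[0.3,1]$.

At the end, one linear solve recovers $w$ from $\mathbf Aw$. The total cost is $\widetilde O(n^{2.372})$.

### C.4 The adaptive policy

*Leverage and the matrix $\widetilde H$.* Let $P_i=\bar C_i^{-1/2}A_i$. Throughout, Cholesky factors may replace matrix square roots. The leverages $\|P_iH^{-1/2}\|_F^2$ sum to $D$.

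Put $\tau_i=\|P_i\widetilde H^{-1/2}G\|_F^2$, where $G$ is a fresh normalized Gaussian matrix with $O(M)$ columns. By the Johnson–Lindenstrauss lemma, every $\tau_i$ is within a factor $2$ of the leverage of block $i$.

At each iteration, draw a separate sample of blocks with probabilities $\min\{1,M\tau_i\}$. It has size $\widetilde O(D)$. By the matrix Chernoff bound, the importance-weighted sum of the $P_i^\top P_i$ over this sample is within a factor $1\pm1/200$ of $H$. By (S) and Lemma 8, $H$ changes by a factor $e^{O(\zeta)}$ per iteration. So this sum can serve as the next $\widetilde H$. The first $\widetilde H$ is computed in $\widetilde O(nD+D^{2.372})$ operations by the row sampling algorithm of [29].

*Condition (W).* By the inequality of arithmetic and geometric means, (6) implies that whenever $\pi_i<1$,
$$\pi_i\ge\frac M\alpha\max\Big\{|x_i|_i+|v_i|_i,\ \ h\sqrt r,\ \ \sqrt{2\tau_i}\,|y_i|_i\Big\}. \tag{11}$$
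The first entry gives (W).

*Condition (S).* A block that is not selected has $\omega_i=0$. By (11), its drift in that iteration is at most $2\alpha\pi_i/M$. Starting from any given iteration, the probability that a block stays unselected until its probabilities $\pi_i$ add up to $M$ is at most $e^{-M}$. So the drift between two renewals is at most $2\alpha\le c\zeta$.

*Condition (N).* After the tilts are updated, $\Delta$ becomes
$$(\widetilde H-H)\delta+\sum_i(\omega_i-1)A_i^\top\bar C_i^{-1}y_i .$$
Measure both terms in the norm $\|H^{-1/2}\cdot\|$. The first is at most $0.03\alpha$.

The second is a sum of independent centered vectors, which vanish when $\pi_i=1$. By (11), each has norm at most $\sqrt{2\tau_i}\,|y_i|_i/\pi_i\le\alpha/M$. Their total variance is at most
$$\sum_{i:\,\pi_i<1}\frac{2\tau_i|y_i|_i^2}{\pi_i}\le\frac{2|y|^2}M\le\frac{32\alpha^2}M .$$
By Bernstein's inequality for vectors, the sum has norm at most $\alpha/2$, except with probability $2e^{-cM}$. The changes of $\beta$ and $H$ multiply the total by $1+O(\zeta)$. It therefore stays below $\alpha$.

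*Selecting blocks without visiting them all.* Both samples use probabilities of the form $\min\{1,\lambda_i\}$. Each $\lambda_i$ can be computed in $\widetilde O(D)$ operations, and we know a bound $\sum_i\lambda_i=\widetilde O(D+\sqrt n)$.

It is enough to be able to draw one index $i$ with a computable probability of at least $c\lambda_i/\sum_j\lambda_j$. Indeed, make a Poisson number of such draws, with mean $\widetilde O(D+\sqrt n)$. The blocks then appear independently, and block $i$ appears with a computable probability of at least
$$1-e^{-M\lambda_i}\ge(1-e^{-M})\min\{1,\lambda_i\}.$$
Thinning the blocks that appear gives the required law, up to $ne^{-M}$ in total variation.

Each $\lambda_i$ is a sum of at most four terms, and by taking a mixture we may treat the terms separately. A term is one of three kinds.

* A constant. We draw $i$ uniformly.
* A multiple of $\bar\psi_i^2$. We keep a binary tree of partial sums.
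* $\|P_iY\|_F^2$, for a matrix $Y$ with $O(M)$ columns. We use the following tree.

Fix independent normalized Gaussian matrices $G_i$ with $O(M^3)$ rows. At each node of a balanced binary tree over the blocks, store $\sum G_iP_i$, summed over the leaves below that node. Multiplying this matrix by $Y$ estimates $\sum\|P_iY\|_F^2$ within a factor $1\pm1/M$. Descend from the root, choosing each child with probability proportional to its estimate. The depth is at most $M$, so leaf $i$ is reached with probability at least $c\|P_iY\|_F^2/\sum_j\|P_jY\|_F^2$. A descent, the computation of a leaf's probability, and the update of a leaf each cost $\widetilde O(D)$.

Reusing the $G_i$ across iterations is legitimate. Consider the ideal run in which blocks are selected with the exact probabilities. It is independent of the $G_i$, so by a union bound all the estimates along it are accurate. As long as they are, thinning lets us couple the actual run with the ideal one.

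*Cost.* We store $\sum_iA_i^\top s_i$, $\|\bar\psi\|_2^2$ and $\|\bar\psi\|_2\sum_iA_i^\top\bar C_i^{-1}v_i$ as running sums. They change only through selected blocks. An iteration handles $\widetilde O(D+\sqrt n)$ blocks, at a cost of $\widetilde O(D)$ each. Forming and factoring $\widetilde H$ costs $\widetilde O(D^{2.372})$. Over $\widetilde O(\sqrt n)$ iterations, the total is $\widetilde O(nD+\sqrt n\,D^{2.372})$.

### C.5 End of the proof

Under either policy, with probability at least $1-1/B$, the hypotheses of Lemma 10 hold throughout the run. Every snapshot then costs $\widetilde O(1)$. At termination $\beta\ge4nrB$, so the value of $w$ is within $1/B$ of the minimum. ∎

## D Proofs of Theorem 5 and Corollary 6

### D.1 Proof of Theorem 5

By Lemma 3, the first step changes the target by $C\varepsilon$ in total variation. After rescaling, Proposition 1 applies with a moderate $\kappa$. So $m,r=\widetilde O(1)$ and $1/\sigma$ is moderate.

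The function (3) is $1$-strongly convex in $w$. Except with probability $\varepsilon$, the norms of the $b_j$ and of $\nabla J(0)$ are bounded by a known moderate number $R$. In that case the minimizer satisfies $\|w^\star\|_F\le R$.

In the variable $w/R$, the problem has the form (4). It has $n+2d\le3n$ blocks, $D=rd$ and a moderate $B$. Its constraints hold at $w^\star$. Lemma 4 provides the evaluations of the $F_i$.

By Proposition 2, in $\widetilde O(\mathsf T(n,d))$ operations we find $w$ with $J(w)\le J(w^\star)+1/B$, except with probability $1/B$. If this budget is exceeded, we stop and return $0$. By strong convexity and (7),
$$\|we(0)-\varphi^\star(0)\|\le CB^{-1/2}.$$
A moderate $B$ makes this at most $\varepsilon\sigma$. After $\sigma\xi'$ is added, the two laws then differ by at most $C\varepsilon$ in total variation. Proposition 1 concludes the proof. ∎

### D.2 Proof of Corollary 6

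By Lemma 3 and rescaling, we may assume that $I\preceq\nabla^2V\preceq(1+\kappa)I$, with $\kappa$ moderate. Use Proposition 2 with $r=1$ to find a point where $V\le\min V+1$, and move it to the origin.

Let $Z(t)=\int e^{-V(x)-t\|x\|^2/2}dx$, and let $\mathbb E_t$ be the corresponding expectation. By convexity, $\langle x,\nabla V(x)\rangle\ge V(x)-V(0)\ge-1$. Integration by parts then gives $t\,\mathbb E_t\|x\|^2\le d+1$. Hence
$$-d\le\frac{d\log Z(t)}{d\log t}\le0. \tag{12}$$

For a moderate $t_0$, the value $Z(t_0)$ is within a factor $1\pm c\varepsilon$ of $Z_0=e^{-V(0)}(2\pi/t_0)^{d/2}$. For $t\le c\varepsilon/d$, the value $Z(t)$ is within a factor $1\pm\varepsilon/10$ of $Z$, because $\mathbb E_0\|x\|^2\le Cd$.

Put $t_k=(1-\eta)^kt_0$ with $\eta\le1/4$, and let $T=\widetilde O(1/\eta)$ be such that $t_T\le c\varepsilon/d$. The densities $q_k\propto e^{-V-t_k\|x\|^2/2}$ follow the iteration (1). Draw independent $X_k\sim q_k$, with unnormalized importance weights $W_k=e^{t_k\|X_k\|^2/2}$, and set
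$$\widehat Z=Z_0\prod_{k<T}W_k^\eta .$$
The product has mean $Z(t_T)/Z(t_0)$. The logarithm of its relative second moment is
$$\sum_{k<T}\log\frac{Z((1-2\eta)t_k)\,Z(t_k)}{Z(t_{k+1})^2}.$$
By (12), $\log Z((1-2\eta)t_k)\le\log Z(t_{k+2})+2d\eta^2$. After this substitution the sum telescopes, and (12) bounds it by $2d\eta+2d\eta^2T=\widetilde O(d\eta)$.

Choose $1/\eta=\widetilde O(d/\varepsilon^2)$ so that this is at most $c\varepsilon^2$, and apply Chebyshev's inequality. Finally, produce each $X_k$ by Theorem 5 with accuracy $1/(20T)$. This adds at most $1/20$ to the failure probability, and the total cost is $\widetilde O(d\,\mathsf T(n,d)/\varepsilon^2)$. ∎
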